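# The asymptotic converse to the Andreotti–Grauert theorem is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Demailly asked whether the asymptotic cohomology of a line bundle on a compact complex $n$-fold equals the infimum of its holomorphic Morse integrals. For every $n\ge3$ and every degree $0<q<n$, we construct a simply connected counterexample: the asymptotic cohomology vanishes, but the Morse integrals are bounded away from zero. We also prove that equality always holds in the remaining cases, namely $q\in\{0,n\}$ or $n\le 2$. The counterexamples are built from twistor spaces and are not Kähler.

## 1. Introduction

Let $L$ be a holomorphic line bundle on a compact connected complex manifold $X$ of dimension $n$. A *curvature form* of $L$ is a form $\alpha=c_1(L,h)$ with $h$ a smooth Hermitian metric. Let $X(\alpha,q)$ be the set where $\alpha$ has signature $(n-q,q)$, and let $X(\alpha,\le q)=\bigcup_{i\le q}X(\alpha,i)$. Put
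$$
\hat h^q(X,L)=\limsup_{k\to\infty}\frac{n!}{k^n}h^q(X,L^k),\qquad
m^q(X,L)=\inf_\alpha\int_{X(\alpha,q)}(-1)^q\alpha^n .
$$
Demailly [D2] also introduced the larger invariant
$$
\hat h^q_{NS}(X,L)=\limsup_{k\to\infty,\ c_1(A)/k\to c_1(L)}\frac{n!}{k^n}h^q(X,A),
$$
where $A$ ranges over all line bundles and the classes converge in Bott–Chern cohomology. The holomorphic Morse inequalities [D1, D2] give
$$
\hat h^q(X,L)\le \hat h^q_{NS}(X,L)\le m^q(X,L).
$$

Demailly asked, for arbitrary compact complex manifolds, whether $\hat h^q_{NS}=m^q$ [D2, Question 1.13] and whether $\hat h^q=m^q$ [D3, §1]. In [D3] he asked the same question for the strong Morse inequalities. Equality would be an asymptotic converse to the Andreotti–Grauert vanishing theorem: small cohomology in degree $q$ would always be explained by a metric with little curvature of index $q$. The statement appears as Conjecture 1 in [F].

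### Previous results

* Demailly proved equality for $q=0$, and dually for $q=n$, on projective manifolds. He also proved it in all degrees on projective surfaces [D3].
* Wu [W] showed that solutions of the Wess–Zumino–Witten equation are limits of Hermitian–Yang–Mills metrics on direct images. Finski [F] developed this correspondence over compact bases. He used it to prove equality when $X$ is projective and $L$ is relatively ample for a submersion onto a curve.
* Ottem [O] disproved the pointwise converse: a $q$-ample line bundle need not be $q$-positive. His argument forces points of the wrong signature to exist, but gives no lower bound for their Morse integral.

The results of Wu and Finski recover optimal metrics on $L$ from the cohomology of its powers. Demailly's question asks whether such metrics exist in general. To my knowledge, no counterexample was known.

### New results

**Theorem A.** *Let $n\ge3$ and $1\le q\le n-1$. There are a simply connected compact complex $n$-fold $X$ and a line bundle $L$ such that*
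$$
\hat h^q(X,L)=\hat h^q_{NS}(X,L)=0,\qquad m^q(X,L)\ge1 .
$$
*If $q\le n-2$, one can moreover arrange that $\hat h^i_{NS}(X,L)=0$ for all $i\le q$, while*
$$\int_{X(\alpha,\le q)}(-1)^q\alpha^n\ge1$$
*for every curvature form $\alpha$.*

Thus both versions of the question, and the version for the strong inequalities, have negative answers.

**Theorem B.** *If $q\in\{0,n\}$, or if $n\le2$, then $\hat h^q(X,L)=m^q(X,L)$ for every line bundle on every compact complex $n$-fold.*

Together the theorems determine exactly the pairs $(n,q)$ for which the conjecture holds for all $(X,L)$. Theorem B is deduced from Popovici's volume formula [P]. Theorem A does not use that formula.

A simpler version of the construction shows that the upper limit defining $\hat h^q$ need not be a limit.

**Proposition C.** *There is a line bundle $L$ on a compact complex threefold such that $6k^{-3}h^1(L^k)$ tends to $64$ along even $k$ and to $0$ along odd $k$.*

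The examples are not Kähler. For projective or Kähler manifolds with $n\geq 3$ and $0<q<n$, the question is not settled here.

### Method

We use two results of Demailly. First, for a holomorphic vector bundle $E$ and a curvature form $\alpha$ of $L$,
$$
h^q(X,L^k\otimes E)\le \operatorname{rk}(E)\,\frac{k^n}{n!}\int_{X(\alpha,q)}(-1)^q\alpha^n+o(k^n). \tag{1}
$$
The strong form of (1) has $\sum_{i\le q}(-1)^{q-i}h^i$ on the left and $X(\alpha,\le q)$ on the right [D1]. Second, for any line bundle $A$ and any $D$ in a fixed finitely generated group of divisors,
$$
|h^q(X,A(D))-h^q(X,A)|\le C\,(\|c_1(A)\|+\|D\|)^{n-1}\|D\| \tag{2}
$$
by [D2, Theorem 1.8(a)].

By (1), $m^q$ controls all twists by vector bundles. We construct a threefold with a rank two bundle $E$ such that $h^1(L^k\otimes E)$ grows like $k^3$, whereas line bundles with class close to $kc_1(L)$ have $h^1=o(k^3)$.

To do so, we blow up a graph of lines in a twistor space. This turns $H^1$ into the kernel of a restriction map in group cohomology. We arrange that this map is essentially $1-\tau+\tau^2$ for a certain group element $\tau$. This operator is invertible for every rank one twist, and zero for a suitable rank two twist.

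## 2. Twistor spaces and group cohomology

Let $p:\mathbb P^3\to S^4=\mathbb{HP}^1$ be the twistor fibration. Regard the quaternions as $2\times2$ complex matrices. The fibre over $A\in\mathbb H$ is the line
$$\ell_A=\{[x:Ax]:x\in\mathbb C^2\setminus 0\}.$$
We use the notation $\ell_A$ for any complex $2\times 2$ matrix $A$. The orientation preserving Möbius group of $S^4$ acts on $\mathbb P^3$ as a subgroup of $PGL_4(\mathbb C)$.

Let $M=\tilde M/\Gamma$ be a compact oriented conformally flat $4$-orbifold. Here $\tilde M$ is a simply connected manifold on which $\Gamma$ acts faithfully and properly. There is a developing map $\tilde M\to S^4$, with holonomy $\rho:\Gamma\to PGL_4(\mathbb C)$. Put
$$
\tilde Z=\tilde M\times_{S^4}\mathbb P^3,\qquad Z=\tilde Z/\Gamma .
$$
Then $\tilde Z$ is a simply connected complex threefold with an equivariant local biholomorphism $\delta:\tilde Z\to\mathbb P^3$. The *twistor space* $Z$ is a compact normal complex space with quotient singularities.

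Let $\Sigma\subset Z$ be the image of the points with nontrivial stabilizer, and put $Z^\circ=Z\setminus\Sigma$. A plane in $\mathbb P^3$ meets every fibre of $p$, so no nontrivial Möbius transformation fixes a plane pointwise. Hence $\dim\Sigma\le1$.

A *line* in $\tilde Z$ is a curve mapped isomorphically by $\delta$ onto a projective line. A line in $Z^\circ$ is an isomorphic image of such a curve. Write $\mathcal O(k)$ for $\delta^*\mathcal O(k)$ and $K\simeq\mathcal O(-4)$ for the canonical bundle of $\tilde Z$. Put $V_k=H^0(\mathbb P^3,\mathcal O(k))$.

For a line $\ell$ and $j>k\ge0$, restriction gives an isomorphism
$$
V_k\xrightarrow{\ \sim\ }H^0\big(\mathcal O(k)/I_\ell^j\mathcal O(k)\big). \tag{3}
$$
Indeed, the map is injective. The graded pieces of the sheaf on the right are $\mathcal O_\ell(k-i)^{\oplus(i+1)}$, so its space of sections has dimension at most $\sum_{i=0}^k(i+1)(k-i+1)=\dim V_k$. By (3) and analytic continuation, $H^0(\tilde Z,\mathcal O(k))=V_k$. In particular, holomorphic functions on $\tilde Z$ are constant.

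A *standard sheaf* $F$ of degree $k$ on $Z$ is the sheaf of invariant sections for some lift of the $\Gamma$-action to $\mathcal O(k)$. It is coherent, and invertible on $Z^\circ$. In such a lift, each $g\in\Gamma$ acts by a constant multiple of the map induced by a matrix representing $\rho(g)$. Two lifts therefore differ by a character of $\Gamma$.

Let $V_F$ denote $V_k$ with the resulting $\Gamma$-action. For a finite-dimensional representation $U$ of $\Gamma$, let $F_U$ be the sheaf of invariant sections of $\mathcal O(k)\otimes U$.

**Lemma 1.** *For every finitely generated subgroup $S\subset\Gamma$, there is a connected nodal curve $Y\subset Z^\circ$, a finite union of lines, such that the image of $\pi_1(Y)\to\Gamma$ is $S$.*

*Proof.* The orbifold locus of $M$ has real codimension at least two, so the fundamental group of its complement surjects onto $\Gamma$. In this complement, choose a connected, piecewise smooth embedded finite graph whose fundamental group has image $S$. Let $R$ be an open regular neighbourhood of the graph in the same complement.

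Subdivide the graph finely. We may then assume that each edge, with endpoints $A,B\in\mathbb H$ in a conformal chart, lies in the ball of centre $A$ and radius $2|B-A|$, and that this ball lies in $R$.

Start with the twistor fibres over the vertices. For each edge, add a line $\ell_C$ with
$$C=A+(B-A)P,$$
where $P$ is a rank one idempotent of norm less than $2$. This line meets $\ell_A$ and $\ell_B$, at the points corresponding to $\ker P$ and $\operatorname{im}P$. It lies over the ball above, because $|(C-A)x|<2|B-A||x|$.

A given point lies on $\ell_C$ only for a nowhere dense set of $P$. We can therefore choose the lines successively so that each is new and avoids all earlier nodes. Distinct lines have distinct tangents where they meet, so the union $Y$ is nodal. The image of $\pi_1(Y)$ contains $S$ by construction. It is contained in $S$ because $Y$ lies over $R$. ∎

Let $I$ be the ideal sheaf of such a curve $Y$. For a $\Gamma$-module $W$, put
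$$
\kappa(W)=\dim\ker\big(H^1(\Gamma,W)\to H^1(S,W)\big).
$$

**Lemma 2.** *Let $F$ be standard of degree $k\ge0$, let $W=V_F\otimes U$, and let $j>k$. Then $H^1(\Gamma,W)$ embeds in $H^1(Z,F_U)$. Moreover $H^0(Z,I^jF_U)=0$, and*
$$
0\le h^1(Z,I^jF_U)-\dim(W^S/W^\Gamma)-\kappa(W)\le h^1(Z,F_U)-\dim H^1(\Gamma,W).
$$

*Proof.* Let $Y_j$ be the subspace defined by $I^j$, and let $\tilde Y_j$ be its inverse image in $\tilde Z$. In suitable coordinates at a node,
$$
I^j=(z_1z_2,z_3)^j=(z_1,z_3)^j\cap(z_2,z_3)^j .
$$
A section of $\mathcal O(k)\otimes U$ on $\tilde Y_j$ is therefore determined by its restrictions to the thickened lines. By (3), each restriction comes from a unique element of $W$. Two intersecting lines give the same element, since the two elements have the same $k$-jet at the node.

Thus $H^0(\tilde Y_j,\mathcal O(k)\otimes U)$ is the space of locally constant $W$-valued functions on $\tilde Y_j$. As a $\Gamma$-module, it is coinduced from the $S$-module $W$.

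Now apply the Cartan–Leray spectral sequence to $\tilde Z\to Z$ and $\tilde Y_j\to Y_j$. It applies because the stabilizers are finite and the sheaves are sheaves of complex vector spaces. Together with Shapiro's lemma, it gives
$$H^0(Z,F_U)=W^\Gamma,\qquad H^0(Y_j,F_U)=W^S,$$
and injections compatible with restriction,
$$
H^1(\Gamma,W)\hookrightarrow H^1(Z,F_U),\qquad H^1(S,W)\hookrightarrow H^1(Y_j,F_U).
$$

Let $J$ be the kernel of $H^1(Z,F_U)\to H^1(Y_j,F_U)$. Then $J\cap H^1(\Gamma,W)$ has dimension $\kappa(W)$. The ideal sequence of $Y_j$ gives $H^0(Z,I^jF_U)=0$ and the exact sequence
$$
0\to W^S/W^\Gamma\to H^1(Z,I^jF_U)\to J\to0 .
$$
Both inequalities follow. ∎

## 3. A building block

Let $\mathbf H^3=\{(\zeta,r)\in\mathbb C\times\mathbb R_{>0}\}$ be hyperbolic space. The map
$$
\mathbf H^3\times\mathbb R\to\mathbb C^2\subset S^4,\qquad(\zeta,r,\theta)\mapsto(\zeta,re^{i\theta})
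$$
is conformal for the product metric, so it is a developing map. The translation
$$\tau:\theta\mapsto\theta+2\pi$$
has **trivial holonomy**.

**Lemma 3.** *Let $Z$ be the twistor space of a compact quotient of $\mathbf H^3\times\mathbb R$ by a discrete group of orientation preserving isometries. Fix a standard sheaf $F$, and let $F_l$ be the standard sheaf obtained by twisting it by $K^{-l}$. Then $h^q(Z,F_l)=o(l^3)$ for every $q$.*

*Proof.* The group of orientation preserving isometries acts properly on $\tilde Z$, so $K^{-1}$ has an invariant Hermitian metric. Let $\alpha$ be its curvature form, and $\eta$ the connection form on its unit circle bundle.

The subgroup $\mathrm{Isom}^+(\mathbf H^3)\times\mathbb R$ acts transitively on $\tilde Z$, because the stabilizer $SO(3)$ of a point acts transitively on the twistor sphere over it. The nowhere vanishing vector field $\xi$ generated by the factor $\mathbb R$ is invariant under this subgroup. So is its natural lift $\hat\xi$ to the circle bundle. Hence $\eta(\hat\xi)$ is constant, and
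$$
\iota_{\hat\xi}d\eta=\mathcal L_{\hat\xi}\eta-d(\eta(\hat\xi))=0 .
$$
Thus $\iota_\xi\alpha=0$, and so $\alpha^3\equiv0$.

By Selberg's lemma, $Z$ is the quotient of a smooth twistor space of the same kind by a finite group. Apply (1) on that smooth space and take invariants. ∎

Let $\mathsf C$ be the reflection group of the compact right-angled dodecahedron $\mathsf P\subset\mathbf H^3$. Let $D_\infty$ be the group generated by the reflections of $\mathbb R$ in $0$ and $\pi$. Let
$$\Pi\subset\mathsf C\times D_\infty$$
be the orientation preserving subgroup. Put $M_*=(\mathbf H^3\times\mathbb R)/\Pi$, and let $Z_*$ be its twistor space. We need three facts.

**(i)** The underlying space of $M_*$ is the double of $\mathsf P\times[0,\pi]$, hence is $S^4$. Therefore $H^1(\Pi,\mathbb Q)=0$ and $\Pi^{\rm ab}$ is finite. Up to twisting by powers of $K$, there are thus only finitely many standard sheaves on $Z_*$. Lemma 3 gives
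$$
h^q(Z_*,F)=o(k^3) \tag{4}
$$
as $k\to+\infty$, uniformly over standard sheaves $F$ of degree $k$.

**(ii)** The element $\tau$ lies in $\Pi$ and is conjugate in $\Pi$ to $\tau^{-1}$. To see this, conjugate by a pair consisting of a reflection in each factor.

**(iii)** Fix $\gamma\in\Pi$ that is loxodromic on $\mathbf H^3$ and trivial on $\mathbb R$. Then every eigenspace of $\gamma$ on $V_k$ has dimension at most $(k+1)^2$.

Indeed, $\rho(\gamma)$ is conjugate to a linear similarity of $\mathbb H$ with ratio different from $1$. It is therefore represented by a diagonalizable $4\times4$ matrix with two eigenvalues of different moduli. A monomial of degree $k$ in eigencoordinates is determined by its eigenvalue together with the exponents of the other two variables.

## 4. The connected sum

Fix a conformal chart around a nonsingular point of $M_*$, containing the closed unit ball of $\mathbb H$. For $0<t<1$, remove the ball $|A|\le t$ from two copies of $M_*$, and glue the annuli $t<|A|<1$ by $A\mapsto tA^{-1}$.

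This gives an oriented conformally flat orbifold $M_t$ with underlying space $S^4$ and orbifold fundamental group
$$
\Gamma=\Pi_1*\Pi_2,\qquad \Pi_i\simeq\Pi .
$$
The holonomy of each $\Pi_i$ is conjugate to that of $\Pi$. Let $Z_t$ be the twistor space of $M_t$.

**Lemma 4.** *For all $t\in(0,1)$ outside a countable set,*
$$
h^1(Z_t,F)\le k^3/6+o(k^3),
$$
*uniformly over standard sheaves $F$ of degree $k\to+\infty$.*

*Proof.* We use the Donaldson–Friedman degeneration [DF], which is explicit in this case.

The part of $Z_*$ over the unit ball is $\Omega=\{[x:y]:|y|<|x|\}$. The space $Z_t$ is obtained by removing $\{|y|\le t|x|\}$ from two copies of $Z_*$ and gluing by $[x:y]\mapsto[y:tx]$.

On $Q=\mathbb P^1\times\mathbb P^1$, let $\Lambda=\mathcal O(1,-1)$. Its fibre at $([x],[y])$ is $\operatorname{Hom}(\mathbb Cx,\mathbb Cy)$. Put
$$
\mathcal N=\{(u,v)\in\Lambda\oplus\Lambda^{-1}:|u|,|v|<1\}.
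$$
Define $r_1,r_2:\mathcal N\to\Omega$ by $r_1=[x:u(x)]$ and $r_2=[y:v(y)]$. With $\Delta$ the unit disc, put
$$
\mathcal W=(Z_*\times\Delta)\setminus\{([x:y],t)\in\Omega\times\Delta:|y|\le|t||x|\}.
$$
Attach one copy of $\mathcal W$ to $\{u\ne0\}\subset\mathcal N$ by $(r_1,uv)$, and a second copy to $\{v\ne0\}$ by $(r_2,uv)$.

We obtain a proper flat family over $\Delta$, given by $t=uv$ on $\mathcal N$. Its fibre over $t\in(0,1)$ is $Z_t$. Its central fibre consists of two copies of the blow-up of $Z_*$ along the line $\ell=\{y=0\}$, meeting transversally along their exceptional divisors $Q$.

Let $F_1,F_2$ be standard sheaves of degree $k\geq 0$ on $Z_*$. Then $r_1^*F_1\simeq\mathcal O(k,0)$ and $r_2^*F_2\simeq\mathcal O(0,k)$. Define a sheaf $\mathcal F$ on the family as follows. On the $i$-th copy of $\mathcal W$ it is the pullback of $F_i$. On $\mathcal N$ it is $r_1^*F_1$, identified with $r_2^*F_2$ over $\{v\neq0\}$ by multiplication by $v^k$. This sheaf is coherent and flat over $\Delta$.

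Every standard sheaf $F$ of degree $k$ on $Z_t$ is isomorphic to some $\mathcal F|_{Z_t}$. Indeed, restricting its linearization to $\Pi_1$ and $\Pi_2$ determines $F_1$ and $F_2$. Holomorphic functions on the neck are constant, since the neck is connected and contains lines. So the gluing is unique up to a constant, which can be absorbed by an automorphism of $F_2$.

On the central fibre, omitting pullbacks to the blow-ups, we have
$$
0\to F_2(-(k+1)Q)\to\mathcal F|_{t=0}\to F_1\to0 .
$$
By (3) and (4),
$$
\begin{aligned}
h^1(\mathcal F|_{t=0})&\le h^1(Z_*,F_1)+h^1(Z_*,I_\ell^{k+1}F_2)\\
&\le h^1(Z_*,F_1)+h^1(Z_*,F_2)+\dim V_k=k^3/6+o(k^3).
\end{aligned}
$$
By Grauert's semicontinuity theorem, the set of $t$ where $h^1$ exceeds its value at $0$ is a proper analytic subset of $\Delta$, hence is countable. There are only countably many pairs $(F_1,F_2)$. ∎

**From now on, fix such a $t$ and write $M=M_t$ and $Z=Z_t$.** Since $\Gamma^{\rm ab}$ is finite, $Z$ has finitely many standard sheaves of each degree.

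**Lemma 5.** *We have $H^1(Z,\mathcal O_Z)=0$. Every $\Gamma$-equivariant line bundle on $\tilde Z$ is isomorphic, as a line bundle, to some $\mathcal O(k)$.*

*Proof.* Choose a torsion-free normal subgroup of finite index in $\Pi$. Let $\Gamma'$ be its inverse image under the map $\Pi*\Pi\to\Pi$ that is the identity on each factor. Finite subgroups of $\Gamma$ are conjugate into a factor, so $\Gamma'$ is torsion-free. Put $M'=\tilde M/\Gamma'$, $Z'=\tilde Z/\Gamma'$ and $G=\Gamma/\Gamma'$.

For the twistor space of a compact self-dual manifold, the Penrose transform gives a natural isomorphism $H^1(Z',\mathcal O)\simeq H^1(M',\mathbb C)$ [H, ES]. Taking $G$-invariants, we get
$$H^1(Z,\mathcal O)=H^1(S^4,\mathbb C)=0.$$
By Leray–Hirsch, $H^2(Z',\mathbb Q)=H^2(M',\mathbb Q)\oplus\mathbb Qc_1(Z')$. Taking invariants shows that $H^2(Z,\mathbb Q)$ is one-dimensional and is detected by the degree on a general twistor fibre.

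Let $\mathcal G$ be an equivariant line bundle, of degree $k$ on the twistor fibres. Some power of $\mathcal G^4\otimes K^k$ descends to a line bundle on $Z$ with zero integral Chern class. That line bundle is trivial because $H^1(Z,\mathcal O)=0$. Hence $\mathcal G\otimes\mathcal O(-k)$ is a torsion line bundle on the simply connected manifold $\tilde Z$, so it is trivial. ∎

## 5. A relation detected only in rank two

Let $a\in\Pi_1$ and $b\in\Pi_2$ be the two copies of $\gamma$, and regard $\tau$ as an element of $\Pi_1$. Put
$$
w=b\cdot(\tau b^{-1}\tau^{-1})\cdot(\tau^2b\tau^{-2}),\qquad S=\langle a,w\rangle .
$$
Choose $Y$ for this subgroup by Lemma 1, and let $I$ be its ideal sheaf.

Define a representation $U=\mathbb C^2$ of $\Gamma$ as follows. The factor $\Pi_2$ acts trivially. The factor $\Pi_1$ acts through $\Pi_1\to D_\infty\to O(2)$, with $\tau$ acting as the rotation by $\pi/3$. Then $a$ and $b$ act trivially on $U$, and
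$$
1-\tau+\tau^2=0\quad\text{on }U. \tag{5}
$$

**Proposition 6.** *The following estimates hold as $k\to+\infty$, uniformly in $j>k$.*

*(a) For all standard sheaves $F$ of degree $k$, we have $h^1(Z,I^jF)=o(k^3)$.*

*(b) If $F$ is the standard sheaf of degree $k$ defined by a power of $K^{-1}$, then $h^1(Z,I^jF_U)\ge k^3/3-O(k^2)$.*

*Proof.* Let $W=V_F$ in case (a), and $W=V_F\otimes U$ in case (b). By (iii), the fixed spaces $W^a$ and $W^b$ have dimension $O(k^2)$. Since $\rho(\tau)=1$, the element $\tau$ acts on $V_F$ by a scalar $\lambda$. By (ii), $\lambda=\pm1$. In both cases, the actions of $\tau$ and $b$ on $W$ commute.

Because $\Gamma$ is a free product, each $v\in W$ determines a unique cocycle $c_v:\Gamma\to W$ with
$$
c_v|_{\Pi_1}=0,\qquad c_v(g)=gv-v\quad(g\in\Pi_2).
$$
It is a coboundary exactly when $v\in W^{\Pi_1}+W^{\Pi_2}$. The classes $[c_v]$ therefore form a subspace $\mathcal C\subset H^1(\Gamma,W)$ with
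$$
\dim\mathcal C\ge\dim W-O(k^2). \tag{6}
$$

Put $b_i=\tau^ib\tau^{-i}$, so that $w=b_0b_1^{-1}b_2$. The cocycle rule $c(gh)=c(g)+gc(h)$ gives $c_v(b_i)=\tau^i(b-1)v$. All the $b_i$ act on $W$ as $b$. Hence
$$
c_v(a)=0,\qquad c_v(w)=(1-\tau+\tau^2)(b-1)v. \tag{7}
$$

(a) By (6) and Lemma 4, both inclusions
$$\mathcal C\subset H^1(\Gamma,W)\subset H^1(Z,F)$$
have codimension $o(k^3)$.

Suppose $c_v|_S$ is the coboundary of some $u\in W$. By (7), $u\in W^a$ and
$$
(1-\lambda+\lambda^2)(b-1)v=(w-1)u .
$$
The scalar on the left is $1$ or $3$. So $(b-1)v\in(w-1)W^a$, which confines $v$ to a subspace of dimension at most $\dim W^b+\dim W^a=O(k^2)$. It follows that $\kappa(W)=o(k^3)$. Also $W^S\subset W^a$. The upper bound in Lemma 2 now proves (a).

(b) Here $\lambda=1$, because the action on $K$ is induced by the natural action of $PGL_4(\mathbb C)$ on the canonical bundle of $\mathbb P^3$. By (5) and (7), every $c_v$ vanishes on $S$. Thus
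$$\kappa(W)\ge\dim\mathcal C\ge 2\dim V_k-O(k^2),$$
and the lower bound in Lemma 2 proves (b). ∎

## 6. Proof of Theorem A

### The threefold

Let $\mathcal E$ be the sheaf on $Z$ of invariant sections of $\mathcal O_{\tilde Z}\otimes U$. We construct a resolution $f:X\to Z$ that is an isomorphism outside the disjoint sets $Y$ and $\Sigma$.

* Near $Y$, blow up $I$. The result has one ordinary double point over each node of $Y$. Blow up these points as well.
* Near $\Sigma$, choose a resolution on which $f^*\mathcal E/\text{torsion}$ is locally free. Such a resolution exists by the theorems of Rossi [R] and Hironaka.

Put $E=f^*\mathcal E/\text{torsion}$, a vector bundle of rank two. Write $I\mathcal O_X=\mathcal O_X(-D)$. The curve $Y$ is a local complete intersection, and ordinary double points are rational singularities. So over $Z^\circ$ we have
$$
f_*\mathcal O_X(-jD)=I^j,\qquad R^if_*\mathcal O_X(-jD)=0\qquad(i>0,\ j\ge0). \tag{8}
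$$
Quotient singularities are also rational, so $H^1(X,\mathcal O_X)=0$ by Lemma 5.

We claim that $X$ is simply connected. By Armstrong's theorem [A], the fundamental group of the space $\tilde M/\Gamma$ is the quotient of $\Gamma$ by the subgroup generated by elements with fixed points. The same holds for $\tilde Z/\Gamma$. Since the underlying space of $M$ is $S^4$, the group $\Gamma$ is generated by elements with a fixed point on $\tilde M$. Each such element also fixes a point of the twistor sphere over that point. Thus $\pi_1(Z)=1$. Resolving quotient singularities does not change the fundamental group [K, Theorem 7.8], which proves the claim.

Choose $e\ge1$ such that $K^{-e}$ descends to a line bundle $\mathcal H$ on $Z$. It is a standard sheaf of degree $d=4e$. Define
$$
L=f^*\mathcal H\otimes\mathcal O_X(-(d+1)D).
$$

We need to compare cohomology on $X$ and on $Z$. Let $B$ be a coherent sheaf on $Z$ that is locally free on $Z^\circ$. Let $f^*B\to P$ be a morphism to a vector bundle that is an isomorphism over $Z^\circ$. Then, as $l\to+\infty$,
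$$
h^q(X,L^l\otimes P)=h^q\big(Z,I^{(d+1)l}\mathcal H^l\otimes B\big)+O(l). \tag{9}
$$
To prove this, consider the kernel and cokernel of
$$I^{(d+1)l}\mathcal H^l\otimes B\to f_*(L^l\otimes P),$$
and the higher direct images of $L^l\otimes P$. By (8), each is the tensor product of $\mathcal H^l$ with a fixed coherent sheaf supported on $\Sigma$. Their cohomology has dimension $O(l)$, since $\dim\Sigma\le1$. The Leray spectral sequence gives (9).

### The Morse integrals are bounded below

By (9), Lemma 2 and Proposition 6(b),
$$
h^0(X,L^l\otimes E)=O(l),\qquad h^1(X,L^l\otimes E)\ge d^3l^3/3-O(l^2). \tag{10}
$$
Apply (1) and its strong form with $\operatorname{rk}E=2$. For every curvature form $\alpha$ of $L$, we obtain
$$
-\int_{X(\alpha,1)}\alpha^3\ge d^3,\qquad-\int_{X(\alpha,\le1)}\alpha^3\ge d^3 .
$$

### The asymptotic cohomology vanishes

Let $F_1,\dots,F_N$ be the standard sheaves with degree in $[0,d)$, and put $P_i=(f^*F_i)^{\vee\vee}$. We claim that every line bundle $A$ on $X$ has the form
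$$
A=L^l\otimes P_i\otimes\mathcal O_X(D'),\qquad l\in\mathbb Z,\quad D'\text{ an }f\text{-exceptional divisor}. \tag{11}
$$
Pull $f_*A$ back to $\tilde Z$ and take its double dual. This is an equivariant line bundle. By Lemma 5, $f_*A$ agrees outside $Y\cup\Sigma$ with a standard sheaf, say $\mathcal H^l\otimes F_i$. Hence $A'=A\otimes L^{-l}\otimes P_i^{-1}$ has a trivializing section outside $f^{-1}(Y\cup\Sigma)$. Since $Y\cup\Sigma$ has codimension at least two, this section extends to $(f_*A')^{\vee\vee}$. It is therefore a meromorphic section of $A'$, which proves (11).

Next, $c_1(L)$ and the classes of the exceptional prime divisors are linearly independent in $H^2(X,\mathbb R)$. It suffices to consider rational relations. Restriction to a general twistor fibre shows that the coefficient of $c_1(L)$ is zero. If an exceptional divisor has zero rational class, then some multiple of it is principal, because $H^1(X,\mathcal O)=0$. The corresponding meromorphic function is holomorphic outside a set of codimension two in the compact normal space $Z$. It is therefore constant, and the divisor is zero.

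Now suppose that $k_\nu\to\infty$ and $c_1(A_\nu)/k_\nu\to c_1(L)$. Write $A_\nu$ as in (11). Linear independence gives
$$l_\nu/k_\nu\to1,\qquad \|D'_\nu\|=o(k_\nu).$$
By (2) and (9),
$$
h^q(X,A_\nu)=h^q\big(Z,I^{(d+1)l_\nu}\mathcal H^{l_\nu}\otimes F_{i_\nu}\big)+o(k_\nu^3).
$$
For large $\nu$, the standard sheaf $\mathcal H^{l_\nu}\otimes F_{i_\nu}$ has degree less than $(d+1)l_\nu$. Lemma 2 and Proposition 6(a) show that the right side is $o(k_\nu^3)$ for $q=0,1$. Therefore
$$
\hat h^0_{NS}(X,L)=\hat h^1_{NS}(X,L)=0 .
$$
This proves Theorem A for $(n,q)=(3,1)$.

### Other dimensions and degrees

For $1\le q\le n-2$, put $s=q-1$ and $r=n-3-s$, and take
$$
X'=X\times\mathbb P^r\times\mathbb P^s,\qquad L'=L\boxtimes\mathcal O(1)\boxtimes\mathcal O(-1).
$$
Every line bundle on $X'$ is an exterior product. The Künneth formula gives $\hat h^i_{NS}(X',L')=0$ for $i\le q$. Combined with (10), it also gives
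$$
h^q(X',L'^{\,l}\otimes E)\ge\frac{2d^3\,l^n}{3!\,r!\,s!}-O(l^{n-1}),
$$
while the cohomology in lower degrees is $o(l^n)$. By (1) and its strong form, both Morse integrals in the theorem are at least $1$.

For $q=n-1$, take the inverse of the line bundle constructed for $q=1$. Serre duality exchanges $\hat h^1_{NS}$ and $\hat h^{n-1}_{NS}$, and $\alpha\mapsto-\alpha$ exchanges $m^1$ and $m^{n-1}$. ∎

**Remark.** On a projective threefold, $h^1(L^l\otimes E)=\operatorname{rk}(E)\,h^1(L^l)+O(l^2)$. So $X$ is not projective. It contains rational curves with normal bundle $\mathcal O(1)^{\oplus2}$, so it has no nonzero holomorphic $2$-forms. By Kodaira's theorem, it is therefore not Kähler.

### Proof of Proposition C

Let $N$ be a closed oriented hyperbolic $3$-manifold. For this proof only, take
$$M=N\times\mathbb R/2\pi\mathbb Z,\qquad \Gamma=\pi_1(N)\times\langle\tau\rangle,\qquad S=\langle\tau\rangle.$$
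The twistor space $Z$ is smooth. Choose $Y$ by Lemma 1, and resolve its blow-up as above to obtain $f:X\to Z$. Let $\mathcal H$ be $K_Z^{-1}$ twisted by the character that is trivial on $\pi_1(N)$ and sends $\tau$ to $-1$. Put $L=f^*\mathcal H(-5D)$.

By Lemma 3, all cohomology of $\mathcal H^l$ is $o(l^3)$. Lemma 2 and (8), with $W=V_{\mathcal H^l}$, then give
$$
h^1(X,L^l)=\dim W^\tau+o(l^3).
$$
Here $\dim W=\binom{4l+3}{3}$, and $\tau$ acts on $W$ by $(-1)^l$. ∎

## 7. Proof of Theorem B

On a curve, use a metric of constant curvature. Assume from now on that $n\ge2$.

Write $\operatorname{vol}(L)=\hat h^0(X,L)$. Popovici's theorem [P, Theorem 1.3] states that, on any compact complex manifold,
$$
\operatorname{vol}(L)=\sup_T\int_XT_{ac}^n. \tag{12}
$$
Here $T$ ranges over the positive curvature currents of $L$, and $T_{ac}$ is the absolutely continuous part of $T$.

We produce a suitable current by Hahn–Banach separation. This method is due to Lamari [La]. Separation under a Monge–Ampère constraint also appears in Tosatti's paper on the transcendental Morse inequality [T].

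### Degree zero

A Hermitian form $\omega$ is *Gauduchon* if $\partial\bar\partial\omega^{n-1}=0$. Such forms always exist. Fix a curvature form $\alpha$ of $L$, and put
$$
\deg_\omega L=\int_X\alpha\wedge\omega^{n-1},\qquad
\mu(L)=\inf_{\omega\text{ Gauduchon}}\frac{\max(\deg_\omega L,0)^n}{(\int_X\omega^n)^{n-1}} .
$$
For each Gauduchon form $\omega$, solving a linear elliptic equation gives a curvature form $\alpha_\omega$ with
$$\alpha_\omega\wedge\omega^{n-1}=c\,\omega^n,\qquad c=\frac{\deg_\omega L}{\int_X\omega^n}.$$
The arithmetic–geometric mean inequality gives
$$
\int_{X(\alpha_\omega,0)}\alpha_\omega^n\le\frac{\max(\deg_\omega L,0)^n}{(\int_X\omega^n)^{n-1}}. \tag{13}
$$
Hence $\operatorname{vol}(L)\le m^0(X,L)\le\mu(L)$. It remains to show that $\operatorname{vol}(L)\ge\mu$ when $\mu=\mu(L)>0$.

Fix a smooth positive volume form $\nu$ of total mass one. Let $\mathcal K$ be the set of real $(1,1)$-currents $T$, not necessarily closed, such that
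$$
T\wedge\omega^{n-1}\ge(\mu\nu/\omega^n)^{1/n}\,\omega^n\quad\text{for every Hermitian form }\omega. \tag{14}
$$
Every strictly positive $(n-1,n-1)$-form is the $(n-1)$-st power of a Hermitian form, so $\mathcal K$ consists of positive currents. It is convex, weakly closed, and stable under addition of positive currents. By the arithmetic–geometric mean inequality, it contains every Hermitian form $\beta$ with $\beta^n=\mu\nu$.

Every $T\in\mathcal K$ satisfies $T_{ac}^n\ge\mu\nu$ almost everywhere. To see this, take absolutely continuous parts in (14) for a countable dense family of forms $\omega$, and minimize pointwise over $\omega$.

Let $\mathcal B$ be the weakly closed space of real $i\partial\bar\partial$-exact currents. Fix a Gauduchon form $\omega_0$. Integration against $\omega_0^{n-1}$ vanishes on $\mathcal B$, and its sublevel sets in $\mathcal K$ are weakly compact. Consequently $\mathcal K+\mathcal B$ is weakly closed.

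Suppose that $\alpha\notin\mathcal K+\mathcal B$. By Hahn–Banach, there is a smooth real $(n-1,n-1)$-form $\eta$ such that
$$
\int_X(T-\alpha)\wedge\eta\ge1\qquad\text{for all }T\in\mathcal K+\mathcal B .
$$
This forces $\partial\bar\partial\eta=0$ and $\eta\ge0$. For small $\varepsilon>0$, define a Gauduchon form $\omega$ by $\omega^{n-1}=\eta+\varepsilon\omega_0^{n-1}$. Then, for all $T\in\mathcal K$,
$$\int_X(T-\alpha)\wedge\omega^{n-1}\ge1-\varepsilon\deg_{\omega_0}L>0.$$
Take $T=(\mu\nu/\omega^n)^{1/n}\omega$. Hölder's inequality gives
$$
\deg_\omega L<\int_X(\mu\nu/\omega^n)^{1/n}\omega^n\le\mu^{1/n}\Big(\int_X\omega^n\Big)^{(n-1)/n},
$$
which contradicts the definition of $\mu$.

So $\mathcal K$ contains a curvature current of $L$, and (12) gives $\operatorname{vol}(L)\ge\mu$. We have proved
$$
\operatorname{vol}(L)=m^0(X,L)=\mu(L). \tag{15}
$$

### Degree $n$

By (15), $m^n(X,L)=\operatorname{vol}(L^{-1})$. If this number is zero, there is nothing to prove. Otherwise $X$ is Moishezon, so $K_X$ is the line bundle of a divisor. Serre duality and (2) then give $\hat h^n(X,L)=\operatorname{vol}(L^{-1})$.

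### Surfaces

Only $q=1$ remains. The projective case is proved in [D3], so suppose that $X$ is not projective. A smooth Moishezon surface is projective, hence $\operatorname{vol}(L^{\pm1})=0$. The cases already proved and Riemann–Roch give
$$\hat h^1(X,L)=-c_1(L)^2.$$

There are Gauduchon forms for which $(\deg_\omega L)^2/\int_X\omega^2$ is arbitrarily small. This is clear if some degree is zero. Otherwise all degrees have the same sign, since the Gauduchon forms on a surface form a convex set. The assertion then follows from $\mu(L^{\pm1})=0$.

Applying (13) to $L$ and $L^{-1}$, we obtain
$$
-\int_{X(\alpha_\omega,1)}\alpha_\omega^2
=-c_1(L)^2+\int_{X(\alpha_\omega,0)\cup X(\alpha_\omega,2)}\alpha_\omega^2
\le-c_1(L)^2+\frac{(\deg_\omega L)^2}{\int_X\omega^2}.
$$
Thus $m^1(X,L)=\hat h^1(X,L)$. ∎

## References

Statement numbers for [D2], [F] and [P] refer to the arXiv versions.

[A] M. A. Armstrong, *The fundamental group of the orbit space of a discontinuous group*, Proc. Cambridge Philos. Soc. 64 (1968).

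[D1] J.-P. Demailly, *Champs magnétiques et inégalités de Morse pour la $d''$-cohomologie*, Ann. Inst. Fourier 35 (1985).

[D2] J.-P. Demailly, *Holomorphic Morse inequalities and asymptotic cohomology groups: a tribute to Bernhard Riemann*, Milan J. Math. 78 (2010); arXiv:1003.5067.

[D3] J.-P. Demailly, *A converse to the Andreotti–Grauert theorem*, Ann. Fac. Sci. Toulouse Math. 20 (2011); arXiv:1011.3635.

[DF] S. Donaldson and R. Friedman, *Connected sums of self-dual manifolds and deformations of singular spaces*, Nonlinearity 2 (1989).

[ES] M. Eastwood and M. Singer, *The Fröhlicher spectral sequence on a twistor space*, J. Differential Geom. 38 (1993).

[F] S. Finski, *About Wess–Zumino–Witten equation and Harder–Narasimhan potentials*, arXiv:2407.06034.

[H] N. Hitchin, *Linear field equations on self-dual spaces*, Proc. Roy. Soc. London A 370 (1980).

[K] J. Kollár, *Shafarevich maps and plurigenera of algebraic varieties*, Invent. Math. 113 (1993).

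[La] A. Lamari, *Courants kählériens et surfaces compactes*, Ann. Inst. Fourier 49 (1999).

[O] J. C. Ottem, *Ample subvarieties and $q$-ample divisors*, Adv. Math. 229 (2012).

[P] D. Popovici, *Regularization of currents with mass control and singular Morse inequalities*, J. Differential Geom. 80 (2008); arXiv:math/0603738.

[R] H. Rossi, *Picard variety of an isolated singular point*, Rice Univ. Studies 54 (1968).

[T] V. Tosatti, *Transcendental Morse inequality on Kähler manifolds*, arXiv:2608.30153.

[W] K.-R. Wu, *A Wess–Zumino–Witten type equation in the space of Kähler potentials in terms of Hermitian–Yang–Mills metrics*, arXiv preprint, January 2020.
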